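\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newcounter{bigcounter}
\renewcommand{\thebigcounter}{\Alph{bigcounter}}
\newtheorem{bigtheo}[bigcounter]{Theorem}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{coro}[lema]{Corollary}
\newtheorem{defi}[lema]{Definition}
\newtheorem{problem}[lema]{Problem}
\theoremstyle{definition}
\newtheorem{rema}[lema]{Remark}
\newtheorem{exam}[lema]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rist}{rist}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\lcm}{lcm}

\title[Dimension of iterated monodromy groups]{Iterated monodromy groups of non-parabolic\\ rational functions have positive dimension}
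\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given $f\in\C(z)$ of degree $d\geq2$, let $G_n$ be the monodromy group of the $n$-th iterate of $f$. If critical values do not merge under iteration, then $G_n$ is a wreath product. For postcritically finite maps they do merge, and the size of $G_n$ has been known only in particular families.

We prove that $\log|G_n|\geq c\,d^n$ for some $c>0$, unless $f$ is conjugate to $z^{\pm d}$, to $\pm T_d$ or to a Latt\`es map. This determines the rational functions whose iterated monodromy group has positive Hausdorff dimension. More precisely, outside these three families the group is weakly regular branch. The same holds for every Thurston map with hyperbolic orbifold.

The proof combines three mechanisms: separation of points by local monodromy, averaging of the Riemann--Hurwitz formula, and an induction on the levels which shows that every self-replicating weakly branch group is weakly regular branch.
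\end{abstract}

\subjclass[2020]{37F10, 20E08, 37P05, 14H30}
\keywords{Iterated monodromy group, Hausdorff dimension, weakly branch group, postcritically finite map}

\maketitle

\section{Introduction}\label{sec:intro}

Since the work of Ritt, compositions of rational functions have been studied through their monodromy groups. The monodromy group of $\tilde f\circ h$ permutes the fibers of $h$ as blocks. It is therefore contained in a wreath product, and the basic question is how much of this wreath product it fills.

The case of the iterates $f^n=f\circ\cdots\circ f$ is of special interest. Their monodromy groups $G_n$ form an inverse system, whose limit $G$ is the \emph{profinite iterated monodromy group} of $f$. It acts on the tree of iterated preimages of a point. In arithmetic dynamics $G$ is the generic geometric Galois group of the equations $f^n(x)=t$. If $f$ is postcritically finite, then $G$ is the closure of the finitely generated group $\IMG(f)$, which encodes the Julia set \cite{N}.

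If $d=\deg f$, the iterated wreath product of $n$ symmetric groups $S_d$ has order $(d!)^{(d^n-1)/(d-1)}$. This fixes the scale of the following problem.

\begin{problem}\label{pb:dim}{\bf Dimension problem.}
Determine the functions $f\in\C(z)$ for which $\log|G_n|\geq c\,d^n$ for some $c>0$, that is, for which $G$ has positive Hausdorff dimension.
\end{problem}

For power maps, Chebyshev polynomials and Latt\`es maps the group is virtually abelian and the dimension is zero (see \cite{LP}). The question is whether there are other such maps. Positive dimension is usually obtained from elements which act on a single subtree. This leads to a structural form of the problem, whose terms are recalled in the next section.

\begin{problem}\label{pb:branch}{\bf Branching problem.}
Determine the maps $f$ for which $G$, or $\IMG(f)$ in the postcritically finite case, is weakly branch or weakly regular branch.
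\end{problem}

Both problems are settled for generic maps, by Odoni \cite{O} and by Juul, Kurlberg, Madhu and Tucker \cite{JKMT}. Grigorchuk and \.Zuk \cite{GZ} treated $z^2-1$, and Bartholdi and Nekrashevych \cite{BN} the postcritically finite quadratic polynomials. Pink \cite{P1,P2} computed $G$ for quadratic polynomials and for quadratic rational functions with infinite postcritical set. Later work covers normalized Belyi maps \cite{BEK}, unicritical polynomials \cite{AH} and some cubic polynomials \cite{HLW}. K\"onig, Neftin and Rosenberg \cite{KNR} proved largeness results for compositions of polynomials under non-solvability hypotheses on the factors. Behajaina, K\"onig and Neftin \cite{BKN} studied arbitrary polynomials of composition length two. Each of these results restricts the degree, the ramification or the composition factors. As far as we know, both problems were open in general.

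In this paper we solve them for all rational functions. The three classical families are the only exceptions.

Our starting point is an idea used by \'Alvarez, Bravo and Marde\v si\'c \cite{ABM} for the tangential center problem on zero-cycles. They assume that the critical values of $\tilde f$ and $h$ do not merge. A loop around the image of a critical value of $h$ then acts on one block only. Hence the monodromy group has, for each block, a subgroup which fixes everything outside that block \cite[Lemmas 5.1 and 5.2]{ABM}. They average over these subgroups and argue by induction on the number of composition factors.

For a postcritically finite map the non-merging hypothesis fails for all large iterates. A weaker property survives: suitable loops still act trivially on \emph{some} subtrees. We recover the subgroups acting on one block from this property in three steps.

\begin{description}
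\item[(i)] Loops around points separate the ends of the tree (Section \ref{sec:local}).
\item[(ii)] Averaging the Riemann--Hurwitz formula over $G$ shows that the subgroups generated by these loops have open orbits and cannot commute where their supports meet. Their commutators act on a single subtree (Sections \ref{sec:average} and \ref{sec:normal}).
\item[(iii)] An induction on the levels makes this uniform in $n$ (Section \ref{sec:proofs}).
\end{description}

Some ingredients come from other work. Fixed ends of local monodromy elements were studied by Jones \cite{J}. Genus estimates for fiber products with iterates are a method of Pakovich \cite{Pa}. The use of subgroups with open normalizer follows Caprace, Reid and Willis \cite{CRW}. The double commutator argument of Lemma \ref{lema:double} is due to Grigorchuk \cite{G}.

\section{Main results}\label{sec:main}

Throughout the paper $f\colon S\to S$ is an orientation-preserving branched covering of the sphere, of degree $d\geq2$. It may be a rational function or a Thurston map. Let $e_n(x)$ be the local degree of $f^n$ at $x$. The \emph{postcritical set} $P$ consists of the points $f^n(c)$, where $c$ is critical and $n\geq1$. Put
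\[
\nu(x)=\lcm\{e_n(y)\colon n\geq0,\ f^n(y)=x\}\in\N\cup\{\infty\}.
\]
Then $e_1(x)\nu(x)$ divides $\nu(f(x))$, with the usual conventions for $\infty$.

\begin{defi}\label{defi:parabolic}
We say that $f$ is \emph{parabolic} if $P$ is finite and $\nu(f(x))=e_1(x)\nu(x)$ for every $x\in S$.
\end{defi}

This is equivalent to the orbifold $(S,\nu)$ having Euler characteristic zero. Its signature is then $(\infty,\infty)$, $(2,2,\infty)$, $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. A rational function is parabolic if and only if it is conjugate to $z^{\pm d}$, to $\pm T_d$ or to a Latt\`es map, where $T_d$ is the Chebyshev polynomial (see \cite[\S9]{DH} and \cite{M}).

Fix $t\in S\setminus P$. The sets $f^{-n}(t)$ are the levels of a rooted tree, in which $x$ is joined to $f(x)$. The monodromy group $G_n$ of $f^n$ acts transitively on the $n$-th level. We put $G=\varprojlim G_n$. If $P$ is finite, then $\IMG(f)$ is the image of $\pi_1(S\setminus P,t)$ in $G$, which is dense.

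Let $X=f^{-1}(t)$, and join $t$ to each point of $X$ by a path avoiding the countable set $P$. Lifting these paths identifies the tree with the set $X^*$ of words in $X$. The $n$-th level becomes $X^n$. For $g\in\Aut(X^*)$ and $v\in X^*$, the \emph{section} $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$.

\begin{defi}\label{defi:branch}
Let $H\leq\Aut(X^*)$ be transitive on every level, and let $H_v$ be the stabilizer of a vertex $v$. The \emph{rigid stabilizer} $\rist_H(v)$ is the group of elements of $H$ which act trivially outside the subtree $vX^*$.
\begin{enumerate}
\item $H$ is \emph{self-replicating} if all sections of its elements lie in $H$, and the homomorphism $H_v\to H$, $g\mapsto g|_v$, is onto for every $v$.
\item $H$ is \emph{weakly branch} if $\rist_H(v)\neq1$ for every $v$.
\item A self-replicating group $H$ is \emph{weakly regular branch} if it has a normal subgroup $K\neq1$ with the following property: for all $k\in K$ and $x\in X$, the automorphism acting as $k$ on $xX^*$ and trivially elsewhere belongs to $K$.
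\end{enumerate}
\end{defi}

The groups $G$ and $\IMG(f)$ are self-replicating (see \cite[Ch.~5]{N}). Indeed, the lift of a loop, closed up by the chosen paths, is a loop which represents the section. Conversely, a loop based at $v\in f^{-n}(t)$ is, after a small perturbation, a lift of its image under $f^n$. For infinite $P$ one applies this at each finite level and uses the compactness of $G$.

The \emph{Hausdorff dimension} of $G$ is
\[
\dim G=\liminf_{n\to\infty}\frac{(d-1)\log|G_n|}{(d^n-1)\log d!}.
\]

Our main result solves Problems \ref{pb:dim} and \ref{pb:branch}.

\begin{bigtheo}\label{theo:A}
Let $f$ be a branched covering of the sphere of degree $d\geq2$.
\begin{enumerate}
\item If $f$ is not parabolic, then $G$ is weakly regular branch, and so is $\IMG(f)$ when $P$ is finite. Moreover, there are constants $j$ and $C$ such that, for every $n\geq j$:
\begin{enumerate}
\item the kernel of $G_n\to G_{n-1}$ has order at least $2^{d^{n-j}}$;
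\item some non-trivial element of $G_n$ moves at most $d^j$ points;
\item a point stabilizer of $G_n$ has at most $Cn$ orbits on $f^{-n}(t)$.
\end{enumerate}
\item If $f$ is parabolic, then $G$ is virtually abelian and $|G_n|\leq6d^{6n}$.
\end{enumerate}
In particular, $\dim G>0$ if and only if $f$ is not parabolic.
\end{bigtheo}

Part (2) is well known. Part (1) is obtained from two theorems. The first is geometric and gives the basis of the induction.

\begin{bigtheo}\label{theo:B}
If $f$ is not parabolic, then $G$ is weakly branch. If moreover $P$ is finite, then $\IMG(f)$ is weakly branch.
\end{bigtheo}

\begin{rema}
The idea of the proof is the following. The Riemann--Hurwitz formula, divided by the degree, is an average over $G$. It therefore makes sense for coverings of infinite degree. Among these, the tower of spheres given by the iterates has the least possible average ramification. A quotient of infinite degree must then have the same ramification almost everywhere. This is incompatible with the fact that ramification distinguishes the ends of the tree. So there are no proper quotients of infinite degree, and normal subgroups have open orbits.
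\end{rema}

A weakly branch group can have dimension zero \cite{F}, because the rigid stabilizers of level $n$ may begin to act only far below that level. The second theorem excludes this, and gives the induction step.

\begin{bigtheo}\label{theo:C}
Every self-replicating weakly branch subgroup of $\Aut(X^*)$ is weakly regular branch.
\end{bigtheo}

\begin{rema}
To confine an element to a subtree of level $m$, one must clear the subtrees which branch off at $m$ different levels. This takes about $\log_2m$ rounds of commutators. We show that each round costs a bounded number of levels. For large $m$ the total cost is less than $m$, and then the construction reproduces itself.
\end{rema}

\begin{coro}\label{coro}
Let $f\in\C(z)$ have degree $d\geq2$, and assume that it is not conjugate to $z^{\pm d}$, to $\pm T_d$ or to a Latt\`es map.
\begin{enumerate}
\item The curve $f^n(x)=f^n(y)$ has $O(n)$ irreducible components. The space of complex zero-cycles of $f^n$ is a sum of $O(n)$ irreducible $G_n$-modules.
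\item If $f$ is postcritically finite, then $\IMG(f)$ satisfies no group law.
\item Suppose that $f$ is defined over a number field $k$. For each $n\geq j$, the Galois group of $f^n(x)=a$ over $k$ has order at least $2^{d^{n-j}}$ for all $a\in k$ outside a thin set.
\end{enumerate}
\end{coro}

The constants depend on $f$, and the thin set in (3) depends on $n$. We do not compute $\dim G$, and we make no claim about the whole tower over one fixed number $a$.

We end the section with two examples.

\begin{exam}
Let $\zeta$ be a primitive cube root of unity and $f(z)=1+(\zeta-1)/z^3$. The critical points are $0$ and $\infty$, and
\[
0\mapsto\infty\mapsto1\mapsto\zeta\mapsto\zeta .
\]
The orbifold has signature $(3,9,9)$, so $f$ is not parabolic. We have $f^{-1}(\zeta)=\{1,\zeta,\zeta^2\}$ and $\zeta^2\notin P$. A loop around $\zeta$ thus acts trivially on the subtree corresponding to $\zeta^2$, and reproduces itself on the subtree corresponding to $\zeta$. The subtrees on which it acts trivially accumulate at exactly one other end. This is the situation of Case 3 in Section \ref{sec:local}. By Theorem \ref{theo:A}, $\dim G>0$.
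\end{exam}

\begin{exam}
Let $f$ be a non-parabolic rational function. The group $G\times G$ acts on $(X\times X)^*$ as the iterated monodromy group of the map $(f,f)$ of $S\times S$. It is self-replicating and has non-trivial elements which act trivially on a subtree. However, it acts on the $d^{2n}$ vertices of level $n$ through a group of order $\exp O(d^n)$, so its dimension is zero. Hence Theorem \ref{theo:B} is not a formal consequence of these two properties.
\end{exam}

\section{Local monodromy of the iterates}\label{sec:local}

In this section we show that loops around points separate the ends of the tree.

Let $\partial=X^{\N}$ be the space of ends, with its uniform probability measure $\mu$. Let $[v]\subset\partial$ be the set of ends passing through the vertex $v$. The compact group $G$ acts transitively on $\partial$. Hence each orbit map $G\to\partial$ is open and carries Haar measure to $\mu$, and open subgroups have open orbits. For $g\in G$, let $\Fix g\subset\partial$ be its fixed set and $\Fix^\circ g$ the interior of this set. We say that $g$ is \emph{trivial near} $\eta$ if $\eta\in\Fix^\circ g$.

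A small loop around $p\in S$ defines a conjugacy class in every $G_n$, and hence one in $G$. We fix an element $\sigma_p$ of this class. If $P$ is finite, we take it in $\IMG(f)$. The usual description of the lifts of a small loop gives the following facts.
\begin{itemize}
\item The cycles of $\sigma_p$ on $X^n$ correspond to the points $x\in f^{-n}(p)$, compatibly for different $n$. The cycle of $x$ has length $e_n(x)$.
\item The section of $\sigma_p^{e_n(x)}$ at a vertex of this cycle is conjugate in $G$ to $\sigma_x$.
\item The order of $\sigma_x$ is $\nu(x)$. In particular, $\sigma_x=1$ if and only if $x\notin P$.
\end{itemize}
Thus, given $p$, every end $\eta$ determines a \emph{backward orbit} $(x_n)_{n\geq0}$, with $x_0=p$ and $f(x_{n+1})=x_n$. The length of the $\sigma_p$-orbit of $\eta$ is
\[
\ell_p(\eta)=\sup_n e_n(x_n)\in\N\cup\{\infty\}.
\]

Let $\I$ be the set of all $G$-conjugates of the elements $\sigma_p^j$, with $p\in S$ and $j\geq1$. If $\tau\in\I$ fixes a vertex $v$, then $\tau|_v\in\I$.

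\begin{lema}\label{lema:boundary}
The set $\Fix\sigma_p^j\setminus\Fix^\circ\sigma_p^j$ is empty unless $p$ lies on a periodic orbit without critical points. In that case it contains at most one end, namely the one whose backward orbit is periodic.
\end{lema}

\begin{proof}
Let $\eta\in\Fix\sigma_p^j$ have backward orbit $(x_n)$. If some $x_n\notin P$, then $\sigma_{x_n}=1$, and $\sigma_p^j$ is trivial near $\eta$.

Assume that $x_n\in P$ for all $n$. Infinitely many $x_n$ lie in the forward orbit of one critical point $c$. Then $f^k(c)=p$ for infinitely many $k$, so this forward orbit is finite. Hence some point occurs as $x_n$ infinitely often, and all $x_n$ lie on the periodic orbit of $p$. Since $e_n(x_n)$ divides $j$ for all $n$, this orbit has no critical point. So $e_n(x_n)=1$, and $(x_n)$ corresponds to a single end.
\end{proof}

\begin{defi}
For $\eta,\eta'\in\partial$, we write $\eta\approx\eta'$ if the same elements of $\I$ are trivial near $\eta$ and near $\eta'$.
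\end{defi}

This is a $G$-invariant equivalence relation, so all its classes are translates of one another.

\begin{lema}\label{lema:approx}
\begin{enumerate}
\item If every $\tau\in\I$ which is trivial near $\eta$ fixes $\eta'$, then $\eta\approx\eta'$.
\item If the classes of $\approx$ are finite, then they are single points.
\end{enumerate}
\end{lema}

\begin{proof}
(1) Write $\eta'=h\eta$ with $h\in G$. Fix $\tau\in\I$ and consider the open set $A=\{g\in G\colon g\eta\in\Fix^\circ\tau\}$. If $g\in A$, then $g^{-1}\tau g$ is trivial near $\eta$, so $\tau$ fixes $gh\eta$. Thus the open set $Ah\eta$ lies in $\Fix\tau$, and $Ah\subset A$.

Since $G$ is compact, there are powers $h^k$, $k\geq1$, arbitrarily close to $1$. Given $a\in A$, choose $k\geq1$ with $ah^{-k}\in A$. Then $ah^{-1}=(ah^{-k})h^{k-1}\in A$. Hence $Ah=A$. In particular $1\in A$ if and only if $h\in A$, which is the claim.

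(2) If $\eta\approx\eta'$, then $v\eta\approx v\eta'$ for every vertex $v$. Indeed, an element $\tau\in\I$ either moves $v$, and then moves both ends, or fixes $v$, and then $\tau|_v\in\I$.

Suppose that the classes are not single points, and let $\xi\in\partial$. For each $n$ write $\xi=v\eta$ with $v\in X^n$, and choose $\eta'\approx\eta$ with $\eta'\neq\eta$. Then $v\eta'$ is an end in $[v]$, equivalent to $\xi$ and different from it. So the class of $\xi$ is infinite.
\end{proof}

\begin{prop}\label{prop:sep}
Assume that $f$ is not parabolic.
\begin{enumerate}
\item For any two distinct ends $\eta,\eta'$, some $\tau\in\I$ is trivial near $\eta$ and moves $\eta'$.
\item There is $\tau\in\I$, with $\tau\neq1$ and $\Fix^\circ\tau\neq\emptyset$, such that either $\mu(\Fix\tau)>1/2$ or $\Fix\tau$ is not open.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lema:approx}, for (1) it suffices to show that the classes of $\approx$ are finite. We distinguish three cases.

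\smallskip
\noindent\emph{Case 1: $P$ is infinite.} Let $c$ be a critical point with infinite forward orbit, and let $p=f^m(c)$ with $m$ large. If $c'$ is critical and $f^k(c')=p$, then $k-m$ depends only on $c'$, because the orbits of $c$ and $c'$ are infinite. So $|k-m|\leq C_0$, with $C_0$ independent of $m$.

Put $n=m-C_0-1$. Then $\sigma_p$ acts trivially on $X^n$. The forward orbit of each critical point meets $f^{-n}(p)$ at most once, so $\sigma_p$ has at most $2d-2$ non-trivial sections at level $n$. Also $\sigma_p\neq1$, since $p\in P$. This gives (2) for large $m$.

By Lemma \ref{lema:boundary}, the ends moved by $\sigma_p$ form a union of classes. Hence some class, and so every class, meets at most $2d-2$ of the sets $[v]$ with $v\in X^n$. As $n$ is arbitrarily large, the classes are finite.

\smallskip
\noindent\emph{Case 2: $P$ is finite, and some non-periodic point is eventually mapped to a periodic critical point.} Replacing $f$ by an iterate does not change $P$, $\I$ or the action of $G$ on $\partial$. So we may assume that $f(y)=f(p)=p$ for some $y\neq p$, and that $a=e_1(p)\geq2$. Note that $a<d$. By Lemma \ref{lema:boundary}, the function $\ell_p$ is constant on each class.

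Let $\eta$ be an end with backward orbit $(x_n)$, where $x_0=p$. If $x_n=p$ for all $n$, then $\ell_p(\eta)=\infty$. Otherwise, let $i=i(\eta)$ be the last index with $x_i=p$. Every value $i\geq0$ occurs. The points $x_{i+1},x_{i+2},\ldots$ are distinct and $f(P)\subset P$. So $x_n$ is neither critical nor postcritical for $n>i+|P|+1$. Consequently there is a constant $k\geq1$ such that
\begin{equation}\label{eq:length}
a^{i}\leq\ell_p(\eta)<a^{i+k},
\end{equation}
and $\ell_p$ is constant on $[v]$, where $v$ is the vertex of $\eta$ at level $i+k$.

For $j=(a^{i+k})!$, the element $\sigma_p^j$ is non-trivial and is trivial near all ends with $i(\eta)\leq i$. The other ends form a set of measure $(a/d)^{i+1}$. This gives (2) for large $i$.

Now let $n>5k$. Consider the equivalence relation on $X^n$ generated by the pairs of vertices which carry $\approx$-equivalent ends. Its classes form an imprimitivity system of $G_n$. Let $b$ be the size of the blocks. The system corresponds to a factorization $f^n=A\circ B$ into branched coverings of spheres, with $\deg B=b$. Each class of $\approx$ meets at most $b$ of the sets $[v]$ with $v\in X^n$. So it suffices to bound $b$ independently of $n$.

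Choose three ends with $i(\eta)=n-2k$, $n-3k$ and $n-4k$. Let $j_1,j_2,j_3$ be the values of $\ell_p$ at these ends. They are distinct by \eqref{eq:length}. Again by \eqref{eq:length}, every end $\eta$ with $\ell_p(\eta)=j_s$ satisfies
\[
n-5k<i(\eta)<n-k.
\]
The second inequality shows that $\{\ell_p=j_s\}$ is the union of the sets $[v]$ over a subset $Y_s\subset X^n$. This subset is a $\sigma_p$-invariant union of blocks. Its cycles therefore correspond to a non-empty union of fibers of $B$. The first inequality shows that these fibers lie in $f^{-5k}(p)$.

The sets $Y_1,Y_2,Y_3$ are disjoint, so $B$ has three distinct fibers with at most $d^{5k}$ points each. The Riemann--Hurwitz formula gives $2b-2\geq3(b-d^{5k})$. Hence $b\leq3d^{5k}$.

\smallskip
\noindent\emph{Case 3: $P$ is finite, and every periodic orbit containing a critical point is completely invariant.} The points with $\nu=\infty$ are exactly the points of these orbits. As $f$ is not parabolic, there is $x$ with $e_1(x)\nu(x)\neq\nu(f(x))$. By complete invariance, the forward orbit of $x$ avoids the points with $\nu=\infty$. Choose $r\geq1$ such that $p=f^r(x)$ is periodic, of period $q$ say. The orbit of $p$ has no critical point, and $j=e_r(x)\nu(x)$ is a proper divisor of $\nu(p)$.

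Put $\tau=\sigma_p^j$. Then $\tau\neq1$, and $\tau$ acts trivially on the subtrees below the cycle of $x$. Let $\xi$ be the end whose backward orbit is periodic. At each vertex of $\xi$ whose level is a multiple of $q$, the section of $\tau$ is conjugate to $\tau$. Hence $\xi$ lies in the closure of $\Fix^\circ\tau$ but not in $\Fix^\circ\tau$. This gives (2).

Suppose that $h\xi\approx\xi$, with $h\in G$. Then the set $A=\{g\colon g\xi\in\Fix^\circ\tau\}$ satisfies $Ah=A$. Since $1\in\overline A\setminus A$, also $h\in\overline A\setminus A$. Thus $h\xi\in\Fix\tau\setminus\Fix^\circ\tau$, and $h\xi=\xi$ by Lemma \ref{lema:boundary}. So the classes are single points.
\end{proof}

\section{Averaging over the monodromy group}\label{sec:average}

In this section and the next we assume that $f$ is not parabolic.

Let $A$ be a closed subgroup of $G$. For $p\in P$ and $g\in G$, let $\ell_p^A(g)$ be the length of the $\sigma_p$-orbit of $gA$ in $G/A$. Define
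\[
\rho(A)=\sum_{p\in P}\int_G\Bigl(1-\frac1{\ell_p^A(g)}\Bigr)dg\in[0,\infty],
\]
where $dg$ is the Haar probability measure and $1/\infty=0$. For the stabilizer $G_\xi$ of an end $\xi$ we have $\ell_p^{G_\xi}(g)=\ell_p(g\xi)$.

If $A$ is open, then $G/A$ is the fiber of a connected branched covering of $S$. We fix a complex structure on the base $S$ and lift it to these coverings. If the covering has genus $\gamma$, the Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
\rho(A)=2+\frac{2\gamma-2}{[G:A]}.
\end{equation}
For $v\in X^n$, the covering which corresponds to $G_v$ is $f^n$, and it has genus zero.

\begin{lema}\label{lema:rho}
\begin{enumerate}
\item If $A_1\supset A_2\supset\cdots$ are open subgroups with intersection $A$, then $\rho(A_n)\to\rho(A)$.
\item If $A$ is closed and has infinite index, then $\rho(A)\geq2$.
\item For every end $\xi$, we have $\rho(G_\xi)=2$.
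\item For distinct ends $\xi,\xi'$, we have $\rho(G_\xi\cap G_{\xi'})>2$.
\end{enumerate}
\end{lema}

\begin{proof}
The functions $\ell_p^{A_n}$ increase to $\ell_p^A$, so (1) follows by monotone convergence. Then (2) follows from \eqref{eq:RH}, since $\gamma\geq0$. For (3), take the stabilizers of the vertices of $\xi$, for which $\gamma=0$.

To prove (4), note that the orbit length for $G_\xi\cap G_{\xi'}$ is $\lcm(\ell_p(g\xi),\ell_p(g\xi'))$. By Proposition \ref{prop:sep}, some element $g_0^{-1}\sigma_p^jg_0$ is trivial near $\xi$ and moves $\xi'$. For all $g$ near $g_0$, the element $\sigma_p^j$ then fixes $g\xi$ and moves $g\xi'$. On this set of positive measure, the least common multiple is strictly larger than $\ell_p(g\xi)$. We conclude by (3).
\end{proof}

\begin{prop}\label{prop:finite}
The only finite orbit of $G_\xi$ on $\partial$ is $\{\xi\}$.
\end{prop}

\begin{proof}
Assume that the $G_\xi$-orbit of $\xi'$ has $a<\infty$ points. Let $v_n$ and $v_n'$ be the vertices of $\xi$ and $\xi'$ at level $n$. For fixed $n$, the images of the groups $G_{v_m}$ in $G_n$ decrease to the image of $G_\xi$. So we can choose an increasing sequence $m=m(n)\geq n$ such that
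\[
A_n=G_{v_m}\cap G_{v_n'}
\]
has index $a_n\leq a$ in $G_{v_m}$. Then $[G:A_n]=a_nd^m$.

The function field of the covering associated to $A_n$ is the compositum of two rational function fields. It has degrees $a_n$ and $a_nd^{m-n}$ over them. Its genus is therefore at most $(a_n-1)(a_nd^{m-n}-1)$, the arithmetic genus of a curve of this bidegree in $\mathbb P^1\times\mathbb P^1$. By \eqref{eq:RH},
\[
\rho(A_n)\leq2+2a\,d^{-n}.
\]
The groups $A_n$ decrease to $G_\xi\cap G_{\xi'}$. By Lemma \ref{lema:rho} (1) and (4), $\xi'=\xi$.
\end{proof}

\begin{prop}\label{prop:max}
Let $H$ be a closed subgroup of $G$ which contains every element of $\I$ that is trivial near $\xi$. Then either $H$ is open or $H$ fixes $\xi$.
\end{prop}

\begin{proof}
Fix $p\in P$. By Lemma \ref{lema:boundary}, the following holds for almost every $g\in G$: if $\ell=\ell_p(g\xi)$ is finite, then $g^{-1}\sigma_p^\ell g$ is trivial near $\xi$, and so belongs to $H$. Hence
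\begin{equation}\label{eq:compare}
\ell_p^H(g)\leq\ell_p(g\xi)\quad\text{for almost every }g.
\end{equation}

Assume that $H$ is not open, so that it has infinite index. Then $\rho(H)\geq2=\rho(G_\xi)$. Therefore equality holds in \eqref{eq:compare} almost everywhere, for every $p$.

Let $h\in H$. We have $\ell_p^H(gh)=\ell_p^H(g)$, and Haar measure is right invariant. It follows that $\ell_p(gh\xi)=\ell_p(g\xi)$ for almost every $g$. Thus $\rho(G_\xi\cap G_{h\xi})=\rho(G_\xi)=2$, and $h\xi=\xi$ by Lemma \ref{lema:rho} (4).
\end{proof}

\section{Locally normal subgroups}\label{sec:normal}

A closed subgroup $L\leq G$ is \emph{locally normal} if its normalizer is open. For a vertex $w$, put
\[
L|_w=\{g|_w\colon g\in L,\ g(w)=w\}.
\]
This is a closed subgroup of $G$. We first show that far down the tree it has a large normalizer.

\begin{lema}\label{lema:local}
Let $L$ be locally normal and $\eta\in\partial$. For every sufficiently deep vertex $w$ of $\eta$, the group $L|_w$ is normalized by every $\tau\in G$ with $\Fix^\circ\tau\neq\emptyset$.
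\end{lema}

\begin{proof}
The group $L$ has finitely many conjugates, and some open subgroup $U$ normalizes all of them. If $L'$ is a conjugate and $L'|_w=L|_w$, then the same equality holds at all vertices below $w$. So every sufficiently deep vertex $w$ of $\eta$ has two properties:
\begin{enumerate}
\item[(a)] if a conjugate $L'$ satisfies $L'|_u=L|_u$ at some vertex $u$ of $\eta$, then $L'|_w=L|_w$;
\item[(b)] $[w]\subset U\eta$.
\end{enumerate}

Let $\tau\in G$ act trivially on the subtree $vX^*$. Since $G$ is self-replicating, there is $g\in G_w$ with $g|_w=\tau$. Put $L'=gLg^{-1}$. The element $g$ fixes $wv$ and has trivial section there, so $L'|_{wv}=L|_{wv}$.

By (b), some $h\in U$ maps $wv$ to a vertex $u$ of $\eta$. As $h$ normalizes both $L$ and $L'$, conjugation by $h|_{wv}$ gives $L'|_u=L|_u$. By (a),
\[
L|_w=L'|_w=\tau\,(L|_w)\,\tau^{-1}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:open}
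If a locally normal subgroup $L$ moves an end $\eta$, then the orbit $L\eta$ is open.
\end{prop}

\begin{proof}
The orbit $L\eta$ is invariant under a subgroup of finite index in $G_\eta$. By Proposition \ref{prop:finite} it is infinite. Being compact and homogeneous, it has no isolated point.

Take $w$ as in Lemma \ref{lema:local}, and write $\eta=w\xi$. Then $M=L|_w$ moves $\xi$. Let $Q$ be the closed subgroup generated by the elements of $\I$ which are trivial near $\xi$. It fixes $\xi$, and it normalizes $M$ by Lemma \ref{lema:local}. So $H=MQ$ is a closed subgroup which moves $\xi$. By Proposition \ref{prop:max}, $H$ is open. Hence $M\xi=H\xi$ is open, and so is $L\eta$.
\end{proof}

\begin{prop}\label{prop:comm}
If two locally normal subgroups $L_1$ and $L_2$ both move an end $\eta$, then $[L_1,L_2]$ moves $\eta$.
\end{prop}

\begin{proof}
Assume that $[L_1,L_2]$ fixes $\eta$. Let $U$ be an open subgroup which normalizes $L_1$ and $L_2$. Then $[L_1,L_2]$ fixes the open set $U\eta$ pointwise. By Proposition \ref{prop:open}, we can choose a vertex $w$ of $\eta$ with
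\[
[w]\subset U\eta\cap L_1\eta\cap L_2\eta,
\]
and such that Lemma \ref{lema:local} applies to $L_1$ at $w$.

The groups $M=L_1|_w$ and $L_2|_w$ are transitive on $\partial$, and they commute. Hence $M$ acts freely and transitively on $\partial$.

Let $\tau$ be as in Proposition \ref{prop:sep} (2), and let $\xi\in\Fix^\circ\tau$. The map $m\mapsto m\xi$ is a homeomorphism $M\to\partial$ which carries Haar measure to $\mu$. Since $\tau$ normalizes $M$, we have $\tau(m\xi)=(\tau m\tau^{-1})\xi$. So $\Fix\tau$ corresponds to the centralizer of $\tau$ in $M$. This subgroup has non-empty interior, and is therefore open. It is proper because $\tau\neq1$, so its measure is at most $1/2$. This contradicts the choice of $\tau$.
\end{proof}

\section{Proof of Theorems \ref{theo:A}, \ref{theo:B} and \ref{theo:C}}\label{sec:proofs}

We can now construct elements which act on a single block.

\begin{proof}[Proof of Theorem \ref{theo:B}]
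Let $\Gamma=G$, or $\Gamma=\IMG(f)$ if $P$ is finite. In both cases $\Gamma$ is dense in $G$ and contains every $\sigma_p$. Let $\St(n)$ be the kernel of $G\to G_n$. Fix a vertex $v$ and an end $\xi\in[v]$.

For each $\eta\notin[v]$, Proposition \ref{prop:sep} gives an element $g^{-1}\sigma_p^jg$ which is trivial near $\eta$ and moves $\xi$. Both conditions are open in $g$, so we may take $g\in\Gamma$. By compactness, there are vertices $w_1,\ldots,w_r$ of a common level $n$ and elements $\tau_1,\ldots,\tau_r\in\Gamma$ such that the sets $[w_i]$ cover $\partial\setminus[v]$, and $\tau_i$ is trivial on $[w_i]$ and moves $\xi$.

Let $F_i$ be the pointwise stabilizer of $[w_i]$ in $\Gamma$, and let $L_i=F_i\cap\St(n)$. Both groups are normalized by $\Gamma\cap\St(n)$, so their closures are locally normal in $G$. Since $\tau_i\in F_i$, the orbit $\overline{F_i}\,\xi$ is open by Proposition \ref{prop:open}. As $\overline{L_i}$ has finite index in $\overline{F_i}$, it also moves $\xi$.

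Put $N_1=L_1$ and $N_{i+1}=[N_i,L_{i+1}]$. Each $N_i$ is normal in $\Gamma\cap\St(n)$ and is contained in $L_1\cap\cdots\cap L_i$. By Proposition \ref{prop:comm} and induction, each $\overline{N_i}$ moves $\xi$. Thus $N_r$ is a non-trivial subgroup of $\rist_\Gamma(v)$.
\end{proof}

For Theorem \ref{theo:C}, let $H\leq\Aut(X^*)$ be self-replicating and weakly branch. We write $\rist$ for $\rist_H$, and ``normal'' means normal in $H$. We denote the derived subgroup of $N$ by $N'$, and its $k$-th derived subgroup by $N^{(k)}$. For a normal subgroup $N$ and $v\in X^n$, put
\[
\psi^n(N)=\{g|_v\colon g\in N\cap H_v\},\qquad
\Phi^n(N)=\{g|_v\colon g\in N\cap\rist(v)\}.
\]
Since $H$ is self-replicating, these subgroups are normal and do not depend on $v\in X^n$. The operators $\psi^n$ and $\Phi^n$ preserve inclusions, and they are the $n$-th iterates of $\psi=\psi^1$ and $\Phi=\Phi^1$. The operator $\Phi$ commutes with intersections, because $g\mapsto g|_v$ is injective on $\rist(v)$.

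Let $R_n=\Phi^n(H)$. The \emph{depth} $\delta(N)$ of a normal subgroup $N\neq1$ is the first level on which $N$ acts non-trivially.

\begin{lema}\label{lema:double}
Let $N\neq1$ be normal.
\begin{enumerate}
\item If $n\geq\delta(N)$, then $\Phi^n(N)\supset R_n'$.
\item The groups $N'$, $\Phi^n(N)$ and $\psi^n(N)$ are non-trivial for all $n$. A finite intersection of non-trivial normal subgroups is non-trivial.
\end{enumerate}
\end{lema}

\begin{proof}
(1) Let $v\in X^n$. Since $H$ is transitive on $X^n$, some $g\in N$ moves $v$. For $a,b\in\rist(v)$, the element $ga^{-1}g^{-1}\in\rist(g(v))$ commutes with $a$ and $b$. With $[x,y]=xyx^{-1}y^{-1}$, this gives $[a,b]=[[a,g],b]\in N$. So $N\supset\rist(v)'$.

(2) An element which moves a vertex $w$ commutes with no non-trivial element of $\rist(w)$. Applying this to an element of $\rist(v)$ and a vertex $w$ below $v$, we get $\rist(v)'\neq1$ for all $v$. By (1), $N$ contains these groups for all deep $v$. This proves the statements on $\Phi^n(N)$, on $\psi^n(N)\supset\Phi^n(N)$, and on intersections. Finally, if $a\in N$ moves $w$, then $a$ does not commute with the subgroup $\rist(w)'$ of $N$. Hence $N'\neq1$.
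\end{proof}

\begin{lema}\label{lema:depth}
There are a normal subgroup $M\neq1$ and a constant $c$ such that every normal subgroup $N\neq1$ satisfies:
\begin{enumerate}
\item $\psi^n(N)\supset M$ for all $n\geq\delta(N)$;
\item $\delta(N')\leq\delta(N)+c$.
\end{enumerate}
\end{lema}

\begin{proof}
Put $M_0=R_1'$. If $\delta(N)=j$, then $\psi^{j-1}(N)$ has depth one. By Lemma \ref{lema:double} (1),
\begin{equation}\label{eq:recover}
\psi^j(N)\supset M_0.
\end{equation}
In particular $\psi^{q}(M_0)\supset M_0$, where $q=\delta(M_0)$. Let
\[
M=\bigcap_{i=0}^{q-1}\psi^i(M_0).
\]
It is non-trivial by Lemma \ref{lema:double} (2), and it is contained in $\psi^i(M_0)$ for every $i\geq0$. Now (1) follows from \eqref{eq:recover}.

For (2), note that $\psi^j(N')\supset\psi^j(N)'\supset M'$. So $N'$ acts non-trivially on the level $j+\delta(M')$, and we can take $c=\delta(M')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:C}]
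By Lemma \ref{lema:depth} (1), all but finitely many of the groups $\psi^n(R_1)$ contain $M$. By Lemma \ref{lema:double} (2), the normal subgroup
\[
M_1=\bigcap_{n\geq0}\psi^n(R_1)
\]
is therefore non-trivial.

Let $v=x_1\cdots x_m$ be a vertex of level $m$. For $1\leq i\leq m$ put
\[
L_i=\{g\in H_v\colon g|_{x_1\cdots x_{i-1}}\in\rist(x_i)\}.
\]
These are normal subgroups of $H_v$, and their intersection is $\rist(v)$. Since $H$ is self-replicating, the image of $L_i$ under $g\mapsto g|_v$ is $\psi^{m-i}(R_1)$. This image contains $M_1$.

Let $k=\lceil\log_2m\rceil$. List the groups $L_i$, with repetitions, as $2^k$ subgroups. Replace them by their commutators in pairs, and repeat this $k$ times in all. The resulting subgroup lies in every $L_i$, and its image under $g\mapsto g|_v$ contains $M_1^{(k)}$. Hence $R_m\supset M_1^{(k)}$. By Lemma \ref{lema:depth} (2),
\[
\delta(R_m')\leq\delta(M_1)+c\,(\lceil\log_2m\rceil+1).
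\]

Fix $m$ so large that the right-hand side is at most $m$, and put $K_0=R_m'$. Lemma \ref{lema:double} (1), applied to $N=K_0$, gives $\Phi^m(K_0)\supset K_0$. The normal subgroup
\[
K=\bigcap_{i=0}^{m-1}\Phi^i(K_0)
\]
is non-trivial, and $\Phi(K)=\bigcap_{i=1}^{m}\Phi^i(K_0)\supset K$. This inclusion is the property required in Definition \ref{defi:branch} (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
(1)By Theorems \ref{theo:B} and \ref{theo:C}, $G$ is weakly regular branch, and so is $\IMG(f)$ when $P$ is finite. Let $K\leq G$ be as in Definition \ref{defi:branch} (3), and let $j=\delta(K)$. By induction, $G$ contains a copy of $K$ acting on any given subtree and trivially elsewhere.

Take the copies below the $d^{n-j}$ vertices of level $n-j$. They act trivially on $X^{n-1}$ and non-trivially on $X^n$. Their supports in $X^n$ are disjoint, and each has at most $d^j$ points. This proves (a) and (b), and shows that $\dim G>0$.

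The group $\overline K$ is normal and non-trivial, so it moves every end. By Proposition \ref{prop:open} its orbits on $\partial$ are open, so there is a finite number $s$ of them. Then $K$ has at most $s$ orbits on each level. The stabilizer of $v\in X^n$ contains a copy of $K$ on each of the $(d-1)n$ subtrees which branch off the path to $v$. So it has at most $1+s(d-1)n$ orbits on $X^n$. This proves (c).

(2) Since $\sigma_p^{\nu(p)}=1$ whenever $\nu(p)$ is finite, $\IMG(f)$ is a quotient of the fundamental group of the orbifold $(S,\nu)$. For each of the six signatures, this group has an abelian subgroup of index at most $6$. So $G$ has such a subgroup too. Its image in $G_n$ has at most $6$ orbits on $X^n$, and acts on each of them through a regular group. The image thus has order at most $d^{6n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
The components of $f^n(x)=f^n(y)$ correspond to the orbits of a point stabilizer of $G_n$. Their number is the sum of the squares of the multiplicities of the irreducible constituents of the permutation module $H_0(f^{-n}(t);\C)$, which contains the zero-cycles. So (1) follows from Theorem \ref{theo:A} (1)(c). Weakly branch groups satisfy no group law \cite{A}, which gives (2). The Galois group of $f^n(x)=t$ over $k(t)$ contains $G_n$, so (3) follows from Theorem \ref{theo:A} (1)(a) and Hilbert's irreducibility theorem.
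\end{proof}

\end{document}
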